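# Dispersive estimates for many-body Schrödinger operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine when a system of $N$ quantum particles in $\mathbb R^d$, $d\ge3$, with smooth pair potentials decaying faster than the inverse square, obeys the $L^1\to L^\infty$ estimate of the free evolution. This happens if and only if no subsystem has a bound state or a zero-energy resonance. In particular, the estimate holds for nonnegative potentials of any size. The proof carries the barycentric decomposition of Anker and Zhang over to configuration space, and combines it with two norms for which the free evolution is a contraction. Global Strichartz inequalities follow.

**Contents.** 1. Introduction. 2. Preliminaries. 3. Integrated estimates of the propagator. 4. Dispersive estimates. 5. Characterization of the free decay rate. 6. Strichartz inequality. Appendix A. Chains of free propagators. Appendix B. A Green function bound.

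## 1. Introduction

The purpose of this paper is to prove global dispersive estimates for the Hamiltonian
$$-\sum_{i=1}^N\frac1{2m_i}\Delta_{x_i}+\sum_{i<j}V_{ij}(x_i-x_j),\qquad x_i\in\mathbb R^d. \tag{1.1}$$
For two particles the theory is well developed. Journé, Soffer and Sogge [JSS1991] showed that the continuous part of the evolution decays from $L^1$ to $L^\infty$ like the free one, provided that zero is neither an eigenvalue nor a resonance. See also [Yaj1995, RoSc2004, BeGo2012] and the survey [Sch2007].

Much less is known for $N\ge3$. Many-body scattering theory works in $L^2$. It gives asymptotic completeness [IoOC1972, SiSo1987] and weighted decay away from thresholds [JMP1984, Ski1991]. Dispersive estimates were obtained in [RSS2005] for charge transfer models, where a single particle meets potentials moving along prescribed lines. For (1.1) itself, the closest result we know is due to Hong [Hon2017], who proved Strichartz inequalities for small potentials. We are not aware of a global $L^1\to L^\infty$ estimate for three or more mutually interacting particles in dimension $d\ge3$.

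We prove such an estimate for every $N$, without smallness, under a condition which is also necessary. The main difficulty is that the total potential is a sum of decaying functions of the roots $x_i-x_j$, but does not itself decay. Anker and Zhang [AnZh2024] met the same obstruction on symmetric spaces, where the Plancherel density is a product of symbols in the roots without being a symbol. They cut the Weyl chambers into barycentric tiles and used, in each tile, the oscillation in one direction only, that of its vertex. Every root is then either constant along this direction or large on the tile. We apply this idea to the potential.

Let $\mathfrak a$ be a Euclidean space of dimension $\ell\ge1$, spanned by a root system $\Sigma$. The inner product need not be invariant under the Weyl group. Put $X=\mathfrak a^d$ and $n=d\ell$. For $x=(x^1,\dots,x^d)\in X$, let $\alpha(x)=(\langle\alpha,x^k\rangle)_{k}\in\mathbb R^d$. We consider
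$$H=-\tfrac12\Delta+V,\qquad V(x)=\sum_{\alpha\in\Sigma^+}V_\alpha(\alpha(x)).$$
Throughout the paper, $d\ge3$ and the $V_\alpha$ are real smooth functions such that, for some $\sigma>2$ and all $\beta$,
$$|\partial^\beta V_\alpha(y)|\le C_\beta\,(1+|y|)^{-\sigma-|\beta|}. \tag{1.2}$$
After removal of the center of mass, (1.1) is the case of $A_{N-1}$, with $\mathfrak a=\{y\in\mathbb R^N:\sum m_iy_i=0\}$ and $|y|^2=\sum m_iy_i^2$. Thus $n=d(N-1)$. Adding external potentials $V_i(x_i)$ to (1.1) gives the case of $A_N$.

A *subsystem* of $H$ is the operator on $\mathfrak b^d$ obtained by keeping the potentials with $\alpha\in\mathfrak b$, where $\mathfrak b\ne0$ is a subspace spanned by roots. It is *proper* if $\mathfrak b\neq\mathfrak a$. For (1.1), these are the internal Hamiltonians of the cluster decompositions. We say that zero is *regular* for $H$ if no nonzero solution of $H\psi=0$ tends to $0$ at infinity.

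**Theorem 1.1** (Free decay rate). *The following conditions are equivalent.*

(i) *There exists $C>0$ such that $\|e^{-itH}\|_{L^1(X)\to L^\infty(X)}\le C|t|^{-n/2}$ for all $t\ne0$.*

(ii) *There exists $\varepsilon>0$ such that $H\ge-\varepsilon\Delta$.*

(iii) *No subsystem, $H$ included, has a negative eigenvalue, and zero is regular for each of them.*

*In particular, (i) holds whenever all $V_\alpha$ are nonnegative.*

Our second result allows the whole system to be bound.

**Theorem 1.2** (Dispersive property with bound states). *Assume that no proper subsystem has a negative eigenvalue, and that zero is regular for every subsystem, $H$ included. Then the eigenvalues of $H$ are negative, the orthogonal projection $P$ onto the span of its eigenfunctions has finite rank, and*
$$\|e^{-itH}(1-P)\|_{L^{q'}(X)\to L^q(X)}\le C\,|t|^{-n(\frac12-\frac1q)}\qquad\forall\,t\neq0,\ \forall\,2\le q\le\infty .$$

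**Remark 1.3.** The condition $\sigma>2$ is sharp, see Remark 5.1. Some smoothness is needed when $d\ge4$, already for two particles [GoVi2006]. We do not treat singular potentials, nor the slower decay expected when a proper subsystem is bound.

Here is an outline of the argument.

- We replace the $L^\infty$ norm by a larger norm and the $L^1$ norm by a smaller one. Forward free evolution in any set of variables is a contraction for both. Evolution along a vertex $\Lambda$ alone then produces integrable decay against every potential whose root is not orthogonal to $\Lambda$.
- The other potentials are constant along $\Lambda$. They form a system of lower rank, which is handled by induction. Running through all vertices gives a parametrix whose error is almost of finite rank.
- The finite rank part is controlled by Wiener's lemma at zero and at infinite energy, and by Mourre theory in between. A bootstrap turns the resulting integrated estimate into pointwise decay.

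Several ingredients have earlier sources. The barycentric tiles are a form of the Ruelle–Simon partition [CFKS1987], and our parametrix is related to the Weinberg–van Winter equation [ReSi1978]. The analogy between symmetric spaces and many-body systems was used in the opposite direction in [MaVa2005]. Expanding the potential into plane waves comes from [JSS1991], and the use of Wiener's lemma from [Bec2011, BeGo2012].

Section 2 introduces the decomposition and the two norms. The integrated estimate is proved in Section 3. We deduce Theorem 1.2 in Section 4, Theorem 1.1 in Section 5, and the Strichartz inequality in Section 6. Two auxiliary lemmas are proved in the appendices.

## 2. Preliminaries

### 2.1. Notation

We write $U(t)=e^{-itH}$, $U_0(t)=e^{it\Delta/2}$ and $D=-i\nabla$. The transpose $T^{\mathsf T}$ refers to the bilinear pairing $(f,g)=\int dx\,fg$. As $H$ is real, functions of $H$ equal their transposes.

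The operators considered below act continuously on the Schwartz space $\mathcal S(X)$, together with their transposes, and the families $T(t)$, $t\ge0$, are strongly continuous there. For $U(t)$ this holds because $V$ is bounded with all its derivatives [Hun1966]. Families are convolved by
$$(T*T')(t)=\int_0^tds\;T(t-s)\,T'(s).$$

An operator is *smoothing* if its kernel belongs to $\mathcal S(X\times X)$. Let $\varrho(a,b)=e^{i(\langle a,x\rangle+\langle b,D\rangle)}$. The smoothing operators are exactly the operators
$$\iint da\,db\;\kappa(a,b)\,\varrho(a,b),\qquad\kappa\in\mathcal S(X\times X), \tag{2.1}$$
and the map from $\kappa$ to the kernel is a topological isomorphism [Fol1989, Chap. 1].

### 2.2. Barycentric decomposition

We recall the construction of [AnZh2024, §2.3]. Let $\alpha_1,\dots,\alpha_\ell$ be any base of $\Sigma$, with dual basis $\Lambda_1,\dots,\Lambda_\ell$. The *tile* with *vertex* $\Lambda_j$ is the cone
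$$\{y\in\mathfrak a:\ 0\le\langle\alpha_k,y\rangle\le\langle\alpha_j,y\rangle\ \ \forall\,k\}.$$
As the base and $j$ vary, we obtain finitely many tiles, which cover $\mathfrak a$.

**Lemma 2.1.** *There exists $c>0$ with the following property. For every $x\in X$ there is a vertex $\Lambda$ such that each root satisfies either $\langle\alpha,\Lambda\rangle=0$ or $|\alpha(x)|\ge c|x|$.*

*Proof.* Let $y$ be the largest component of $x$, and choose a tile containing $y$, with vertex $\Lambda_j$. A root not orthogonal to $\Lambda_j$ has the form $\pm\sum n_k\alpha_k$, with integers $n_k\ge0$ and $n_j\ge1$. Hence
$$|\alpha(x)|\ge|\langle\alpha,y\rangle|\ge\langle\alpha_j,y\rangle=\max_k|\langle\alpha_k,y\rangle|\gtrsim|y|\gtrsim|x|.\qquad\square$$

For a vertex $\Lambda$, the hyperplane $\Lambda^\perp$ is spanned by roots. Let $H^\Lambda$ be the corresponding subsystem, with $H^\Lambda=0$ if $\ell=1$. Every proper subsystem of $H$ is a subsystem of some $H^\Lambda$: apply Lemma 2.1 to a nonzero $x$ orthogonal to $\mathfrak b^d$. Put
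$$I_\Lambda=\sum_{\alpha\in\Sigma^+,\ \langle\alpha,\Lambda\rangle\ne0}V_\alpha(\alpha(x)),\qquad H_\Lambda=H-I_\Lambda,\qquad U_\Lambda(t)=e^{-itH_\Lambda}.$$
If $\Pi_\Lambda$ is the orthogonal projection of $X$ onto $(\mathbb R\Lambda)^d$, then
$$U_\Lambda(t)=(e^{-itH^\Lambda}\otimes1)\;e^{-\frac{it}2\langle\Pi_\Lambda D,D\rangle}, \tag{2.2}$$
and the two factors commute.

### 2.3. Spectral theory of $H$

We use two classical facts about many-body Hamiltonians with potentials satisfying (1.2).

**(F1)** The essential spectrum of $H$ is the half-line starting at $\min_\Lambda\inf\operatorname{spec}H^\Lambda$. Eigenfunctions with eigenvalues below it decay exponentially, hence belong to $\mathcal S(X)$ by elliptic regularity. These are the HVZ and Combes–Thomas theorems, see [HuSi2000].

**(F2)** $H$ has no positive eigenvalue, and the spectral measure of every $\phi\in\mathcal S(X)$ has a smooth density on $(0,+\infty)$. Indeed, there are no positive eigenvalues or thresholds [FrHe1982]. The Mourre estimate therefore holds at every positive energy [PSS1981, HuSi2000]. All iterated commutators of $V$ with the generator of dilations are bounded, so the resolvent smoothness theorem of [JMP1984] applies to every order.

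### 2.4. Two norms on the Schwartz space

On any Euclidean space, and for symmetric matrices $S,A\ge0$, set
$$E_S=e^{-\frac i2\langle SD,D\rangle},\qquad M_A=e^{\frac i2\langle Ax,x\rangle},\qquad e_{A,\xi}(x)=e^{\frac i2\langle Ax,x\rangle+i\langle\xi,x\rangle}.$$
We define
$$|f|_\sharp=\sup_{S\ge0}\|E_Sf\|_{L^\infty},\qquad|f|_\flat=\sup_{A\ge0,\ \xi}|(e_{A,\xi},f)|.$$
These are continuous norms on $\mathcal S$, and
$$\|f\|_{L^\infty}\le|f|_\sharp,\qquad|f|_\flat\le\|f\|_{L^1}.$$

The induction requires spectator variables. For an operator $T$ on $\mathcal S(X)$, let $\|T\|\in[0,+\infty]$ be the least constant such that
$$|(T\otimes1)f|_\sharp\le\|T\|\,|f|_\sharp\qquad\text{and}\qquad|(T^{\mathsf T}\otimes1)f|_\flat\le\|T\|\,|f|_\flat$$
for all Euclidean spaces $Y$ and all $f\in\mathcal S(X\times Y)$. This norm is submultiplicative, and $\|T\otimes1\|\le\|T\|$.

Let $\|T\|_*$ be the least constant such that $|Tf|_\sharp\le\|T\|_*|f|_\flat$ on $\mathcal S(X)$. Then
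$$\|T\|_{L^1\to L^\infty}\le\|T\|_*,\qquad\|T_1TT_2\|_*\le\|T_1\|\,\|T\|_*\,\|T_2^{\mathsf T}\|. \tag{2.3}$$

For a family, $\|T(t)\|$ and $\|T(t)\|_*$ are lower semicontinuous in $t$. We denote by $\mathcal L$ the space of families such that
$$\|T\|_{\mathcal L}=\int_0^{+\infty}dt\;\|T(t)\|<+\infty .$$
It satisfies $\|T*T'\|_{\mathcal L}\le\|T\|_{\mathcal L}\|T'\|_{\mathcal L}$.

**Lemma 2.2.** *For $S,A\ge0$, $a,b\in X$ and $t>0$,*
$$\|E_SM_A\|\le\det(1+SA)^{-1/2},\qquad\|\varrho(a,b)\|=1,\qquad\|U_0(t)\|_*\le(2\pi t)^{-n/2}.$$
*In particular, $\|E_S\|\le1$ and $\|M_A\|\le1$.*

*Proof.* Spectator variables replace $S,A$ by $S\oplus0,A\oplus0$, so we may omit them. The Fresnel integral gives
$$E_S\,e_{A,\xi}(x)=\det(1+SA)^{-1/2}\;e^{\frac i2\langle A'x,x\rangle+i\langle\xi,(1+SA)^{-1}x\rangle-\frac i2\langle S'\xi,\xi\rangle}, \tag{2.4}$$
where $A'=A(1+SA)^{-1}$ and $S'=(1+SA)^{-1}S$. This holds first for $S,A>0$, and then in general by continuity. In the definite case, $A'=(A^{-1}+S)^{-1}$ and $S'=(S^{-1}+A)^{-1}$. Thus $A'$ and $S'$ are always symmetric and nonnegative. Moreover
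$$\det(1+SA)=\det(1+A^{1/2}SA^{1/2})=\det(1+S^{1/2}AS^{1/2})$$
is nondecreasing in $S$ and in $A$.

Integrating (2.4) against $\widehat f(\xi)$, we get
$$\|E_SM_Af\|_{L^\infty}=\det(1+SA)^{-1/2}\,\|E_{S'}f\|_{L^\infty}.$$
Replacing $S$ by $S+S_1$ with $S_1\ge0$ gives $|E_SM_Af|_\sharp\le\det(1+SA)^{-1/2}|f|_\sharp$. For the transpose, (2.4) yields
$$|(e_{A_1,\xi},M_AE_Sf)|=|(E_S\,e_{A+A_1,\xi},f)|\le\det(1+SA)^{-1/2}\,|f|_\flat .$$

Translations and modulations preserve $|\cdot|_\sharp$, since $E_S\varrho(a,b)=\varrho(a,b-Sa)E_S$. They preserve $|\cdot|_\flat$, since they permute the $e_{A,\xi}$ up to unimodular constants.

Finally, as a function of the integration variable, the kernel of $E_SU_0(t)=E_{S+t}$ is some $e_{A,\xi}$ with $A=(S+t)^{-1}$, times a constant of modulus at most $(2\pi t)^{-n/2}$. $\square$

By (2.1), $\|\cdot\|$ is finite on smoothing operators, and continuous for the Schwartz topology of their kernels. Let $\mathcal V$ be the linear span of the smoothing operators and of the multiplication operators $W(\alpha(x))$, where $\alpha\in\Sigma$ and $W$ satisfies (1.2).

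**Lemma 2.3** (Dispersion along a vertex). *Let $W$ satisfy (1.2).*

(a) *The operator $W(\alpha(x))$ has finite norm, and it is a norm limit of such operators with $W\in C_c^\infty(\mathbb R^d)$.*

(b) *If $\langle\alpha,\Lambda\rangle\ne0$, then $E_{t\Pi_\Lambda}W(\alpha(x))$ belongs to $\mathcal L$. So does $E_{t\Pi_\Lambda}\Phi$, for every vertex $\Lambda$ and every smoothing $\Phi$.*

(c) *$U_0V\in\mathcal L$.*

*Proof.* A dyadic partition gives $W=\sum_{j\ge0}2^{-j\sigma}W_j(2^{-j}\,\cdot)$, where the $W_j$ form a bounded subset of $C_c^\infty(\mathbb R^d)$. Write
$$W_j(y)=e^{\frac i2|y|^2}\int d\eta\;w_j(\eta)\,e^{i\eta\cdot y},\qquad\sup_j\|w_j\|_{L^1}<+\infty .$$
Then $W_j(2^{-j}\alpha(x))=M_{A_j}T_j$, where $\langle A_jx,x\rangle=4^{-j}|\alpha(x)|^2$ and $\|T_j\|\le\|w_j\|_{L^1}$. This proves (a).

Next, $\det(1+t\Pi_\Lambda A_j)=(1+4^{-j}\gamma t)^d$, where $\gamma=\langle\alpha,\Lambda\rangle^2/|\Lambda|^2>0$. Since $d\ge3$ and $\sigma>2$, Lemma 2.2 gives
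$$\int_0^{+\infty}dt\,\|E_{t\Pi_\Lambda}W(\alpha(x))\|\lesssim\sum_j2^{-j\sigma}\int_0^{+\infty}dt\,(1+4^{-j}\gamma t)^{-d/2}\lesssim\sum_j2^{-j(\sigma-2)}<+\infty .$$
A smoothing operator can be written $\Phi=M_1\Phi'$ with $\Phi'$ smoothing, so that $\|E_{t\Pi_\Lambda}\Phi\|\lesssim(1+t)^{-d/2}$. This proves (b).

For (c), choose for each root a vertex not orthogonal to it, and write $U_0(t)=E_{t(1-\Pi_\Lambda)}E_{t\Pi_\Lambda}$. $\square$

Duhamel's formula and Gronwall's inequality, applied to each Schwartz function, now give
$$\|U(t)\|\le e^{t\|V\|}\qquad\forall\,t\ge0. \tag{2.5}$$
Hence the Dyson series
$$U=\sum_{k\ge0}(-iU_0V)^{*k}*U_0 \tag{2.6}$$
converges in the norm $\|\cdot\|$, locally uniformly in $t$. The same is true for each $U_\Lambda$.

## 3. Integrated estimates of the propagator

In this section we assume the hypotheses of Theorem 1.2, and write $U_c(t)=U(t)(1-P)$.

**Theorem 3.1.** *The eigenvalues of $H$ are negative, and $P$ is smoothing and of finite rank. Moreover, $\sup_{t\ge0}\|U_c(t)\|<+\infty$, and $U_cW\in\mathcal L$ for every $W\in\mathcal V$.*

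The proof is by induction on $\ell$. If $\ell\ge2$, we may assume the theorem for every $H^\Lambda$, whose projection $P$ vanishes by hypothesis. If $\ell=1$, nothing is assumed.

### 3.1. The barycentric parametrix

**Lemma 3.2.** *$U_\Lambda W\in\mathcal L$ for every vertex $\Lambda$ and every $W\in\mathcal V$.*

*Proof.* We use (2.2). Suppose that $W$ is smoothing, or is a function of a root not orthogonal to $\Lambda$. Then Lemma 2.3(b) applies to the second factor, and the first factor is bounded by induction. Suppose now that $W$ is a function of a root orthogonal to $\Lambda$. Then $e^{-itH^\Lambda}W\in\mathcal L$ by induction, and the second factor is a contraction. $\square$

List the vertices as $\Lambda^{(1)},\dots,\Lambda^{(m)}$, repeating each of them $|\Sigma^+|+1$ times. Put $U_k=U_{\Lambda^{(k)}}$ and $J_k=-iI_{\Lambda^{(k)}}$. Duhamel's formula reads
$$U=U_k+(U_kJ_k)*U=U_k+(UJ_k)*U_k. \tag{3.1}$$
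Iterating the first identity for $k=1,\dots,m$, we obtain
$$U=Q+K*U,\qquad K=(U_1J_1)*\dots*(U_mJ_m), \tag{3.2}$$
where $Q=\sum_{k=1}^m(U_1J_1)*\dots*(U_{k-1}J_{k-1})*U_k$. Iterating the second one for $k=m,\dots,1$, we obtain
$$UJ_1=Q'+(UJ_1)*K',\qquad K'=(U_1J_2)*\dots*(U_{m-1}J_m)*(U_mJ_1), \tag{3.3}$$
where $Q'$ is a finite sum of convolutions of families $U_jJ_k$. By Lemma 3.2, the families $K$, $K'$, $Q'$ and $QW$, for $W\in\mathcal V$, all belong to $\mathcal L$.

Let $h_1,h_2,\dots$ be the Hermite functions on $X$, and let $(h_i\otimes h_j)f=(f,h_j)\,h_i$.

**Proposition 3.3.** *We can write $K=K_0+K_1$, where $\|K_1\|_{\mathcal L}\le\frac12$ and*
$$K_0(t)=\sum_{i,j=1}^\nu f_{ij}(t)\;h_i\otimes h_j,\qquad f_{ij}\in C_c(0,+\infty).$$
*There is a decomposition $K'=K_0'+K_1'$ of the same kind.*

*Proof.* Both $K$ and $K'$ contain each of $J_1,\dots,J_m$. Expand every $J_k$ as a sum over roots, and consider one of the resulting terms. By the pigeonhole principle, its list of roots has the following property:

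$(\star)$ for every vertex $\Lambda$, some root not orthogonal to $\Lambda$ occurs at least twice.

We modify this term in several steps, each with an arbitrarily small error in $\mathcal L$. As all its factors lie in $\mathcal L$, we first restrict every time variable to a bounded interval. Next we replace each $U_k$ by a partial sum of its Dyson series. Then we replace all potentials by compactly supported ones, using Lemma 2.3(a). We are left with a finite sum of families
$$t\longmapsto\int_{t_1+\dots+t_k=t}\chi(t_1,\dots,t_k)\;U_0(t_1)W_1(\alpha_1(x))\cdots U_0(t_k)W_k(\alpha_k(x)).$$
Here $\chi$ is bounded with compact support and $W_j\in C_c^\infty(\mathbb R^d)$. The list $\alpha_1,\dots,\alpha_k$ contains the original one, so it satisfies $(\star)$.

The operator under the integral has bounded norm. We may therefore replace $\chi$ by a function in $C_c((0,+\infty)^k)$ which is close to it in $L^1$. By Lemma A.1, the family is now a continuous compactly supported function of $t>0$, with values in the smoothing operators. It remains to truncate the Hermite expansion of its kernel, which converges uniformly on compact subsets of $\mathcal S(X\times X)$. $\square$

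### 3.2. Estimates of the matrix coefficients

**Proposition 3.4.** *The eigenvalues of $H$ are negative, and $P$ is smoothing and of finite rank. For all $\phi,\phi'\in\mathcal S(X)$, the function $t\mapsto(U_c(t)\phi,\phi')$ is integrable.*

*Proof.* Write $\widehat g(z)=\int dt\,e^{izt}g(t)$. Let $\mathcal A$ be the algebra of the functions $\widehat g$ with $g\in L^1(\mathbb R)$, and let $\mathcal A_+$ be the subalgebra where $g$ vanishes for $t<0$. Elements of $\mathcal A_+$ are continuous on $\{\operatorname{Im}z\ge0\}$ and tend to $0$ at infinity.

We use Wiener's lemma in two local forms. If $F\in\mathcal A$ has no zero on a compact interval, then $1/F$ agrees there with an element of $\mathcal A$. For any $F\in\mathcal A$, the function $1/(1+F)$ agrees near infinity with an element of $1+\mathcal A$.

*Step 1: reduction to finitely many unknowns.* Let $\mathcal B$ be the closure of $\mathcal S(X)$ in the Banach space of tempered distributions with finite norm $|\cdot|_\sharp$. Its elements are continuous functions tending to $0$ at infinity. For $\operatorname{Im}z\ge0$, the operator $\widehat K_1(z)$ acts on $\mathcal B$ with norm at most $\frac12$.

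Fix $\phi\in\mathcal S(X)$. As $\phi$ is the image of $h_1$ under a smoothing operator, $Q(\cdot)\phi$ belongs to $L^1(\mathbb R_+;\mathcal B)$. Define
$$\Psi_0(z)=(1-\widehat K_1(z))^{-1}\widehat{Q\phi}(z),\qquad\Psi_i(z)=(1-\widehat K_1(z))^{-1}h_i\quad(1\le i\le\nu).$$
The Neumann series shows that $(\Psi_0,\varphi)\in\mathcal A_+$ and $(\Psi_i,\varphi)\in\mathbb C+\mathcal A_+$ for every $\varphi\in\mathcal S(X)$. Let
$$u(z)=\int_0^{+\infty}dt\;e^{izt}U(t)\phi=-i(H-z)^{-1}\phi .$$
By (2.5), we may take the Laplace transform of (3.2) in $\mathcal B$ when $\operatorname{Im}z>\|V\|$. This gives
$$u=\Psi_0+\sum_{i=1}^\nu c_i\Psi_i,\qquad c_i=\sum_{j=1}^\nu\widehat f_{ij}\,(u,h_j). \tag{3.4}$$
By analytic continuation, (3.4) holds in $\mathcal S'(X)$ for all $\operatorname{Im}z>0$.

*Step 2: high energy.* Substituting the first identity of (3.4) into the second, we get a linear system $(1-B)c=b$, where $B$ and $b$ have entries in $\mathcal A_+$. Since $\det(1-B)\in1+\mathcal A_+$, Cramer's rule and Wiener's lemma apply. Each $c_i$ thus extends continuously to the real axis near infinity, and agrees there with an element of $\mathcal A$.

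*Step 3: zero energy.* The functions $\Psi_1(0),\dots,\Psi_\nu(0)$ are linearly independent and tend to $0$ at infinity. As zero is regular, the distributions $H\Psi_i(0)$ are linearly independent too. Choose $\varphi_j\in C_c^\infty(X)$ such that $(\Psi_i(0),H\varphi_j)=\delta_{ij}$. Testing $(H-z)u=-i\phi$ against $\varphi_j$, we obtain
$$\sum_{k=1}^\nu c_k\,(\Psi_k,(H-z)\varphi_j)=-i(\phi,\varphi_j)-(\Psi_0,(H-z)\varphi_j).$$
The coefficients and the right-hand side are continuous on $\{\operatorname{Im}z\ge0\}$, and belong locally to $\mathcal A$ on the real axis. The matrix does not depend on $\phi$, and it is the identity at $z=0$. Hence there exists $\delta>0$, independent of $\phi$, such that each $c_i$ extends continuously to $[-\delta,\delta]$ and agrees there with an element of $\mathcal A$.

*Step 4: the spectral measure.* Let $\mu_\phi$ be the spectral measure of $\phi$. Its Poisson integral is $\pi^{-1}\operatorname{Re}(u(z),\overline\phi)$. By (3.4) and the last two steps, $\mu_\phi$ is absolutely continuous on $(-\delta,\delta)$ and near infinity. On each of these sets, its density agrees with an element of $\mathcal A$.

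In particular, $H$ has no eigenvalue in $(-\delta,\delta)$. Proper subsystems have no negative eigenvalues, so (F1) shows by induction that the essential spectrum of $H$ is $[0,+\infty)$. The assertions on $P$ now follow from (F1) and (F2).

The continuous part of $\mu_\phi$ vanishes on $(-\infty,0)$ and has a smooth density on $(0,+\infty)$, by (F2). Its density therefore agrees with an element of $\mathcal A$ near every point of $\mathbb R\cup\{\infty\}$. By a partition of unity, it belongs to $\mathcal A$. This means that $(U_c(t)\phi,\overline\phi)$ is integrable, and we conclude by polarization. $\square$

### 3.3. Proof of Theorem 3.1

We shall use the following observation twice. Suppose that $\|Z(t)\|$ is locally bounded, that $Z_0\in\mathcal L$, and that
$$Z=Z_0+K_1*Z\qquad\text{or}\qquad Z=Z_0+Z*K_1'.$$
Integrating over $[0,T]$ and absorbing the last term gives $\int_0^Tdt\,\|Z(t)\|\le2\|Z_0\|_{\mathcal L}$. Hence $Z\in\mathcal L$. In both applications, local boundedness follows from (2.5).

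First let $\Phi=h_i\otimes h_j$ and $Z=\Phi U_cJ_1$. Multiplying (3.3) on the left by $\Phi(1-P)$, we get
$$Z=\Phi(1-P)Q'+Z*K_0'+Z*K_1'.$$
The first term is in $\mathcal L$. So is the second one, by Proposition 3.4, because
$$Z(t)\,(h_k\otimes h_l)=(U_c(t)J_1h_k,h_j)\;h_i\otimes h_l .$$
Thus $\Phi U_cJ_1\in\mathcal L$, and consequently $K_0*(U_cJ_1)\in\mathcal L$.

Next, multiplying (3.2) on the right by $(1-P)J_1\in\mathcal V$, we get
$$U_cJ_1=Q(1-P)J_1+K_0*(U_cJ_1)+K_1*(U_cJ_1).$$
Hence $U_cJ_1\in\mathcal L$. Finally, (3.1) gives
$$U_c=(1-P)U_1+(U_cJ_1)*U_1 .$$
Since $\|U_1(t)\|$ is bounded and $U_1W\in\mathcal L$ for every $W\in\mathcal V$, both properties pass to $U_c$. $\square$

## 4. Dispersive estimates

The next two results require only (1.2).

**Proposition 4.1** (Small time dispersive estimate). *For every $T>0$, there exists $C_T$ such that $\|U(t)\|_*\le C_T\,t^{-n/2}$ for $0<t\le T$.*

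*Proof.* The $k$-th term of (2.6) is an integral, over a simplex of volume $t^k/k!$, of products
$$(-i)^k\,U_0(t_0)VU_0(t_1)\cdots VU_0(t_k),\qquad t_0+\dots+t_k=t.$$
One of the $t_j$ is at least $t/(k+1)$. Applying (2.3) and Lemma 2.2 around this factor, we obtain
$$\|U(t)\|_*\le(2\pi t)^{-n/2}\sum_{k\ge0}\frac{(k+1)^{n/2}\,(t\|V\|)^k}{k!}.\qquad\square$$

**Theorem 4.2** (Large time dispersive estimate). *Let $P$ be a smoothing spectral projection of $H$, possibly zero, and let $U_c=U(1-P)$. If $U_cV\in\mathcal L$, then $\|U_c(t)\|_*\lesssim t^{-n/2}$ for all $t>0$.*

*Proof.* Consider the operator-valued measure
$$\Omega(ds)=(1-P)\,\delta_0(ds)-iU_c(s)V\,ds$$
on $[0,+\infty)$. Its total variation $\omega$ in the norm $\|\cdot\|$ is finite. Duhamel's formula gives $U_c=\Omega*U_0=U_0*\Omega^{\mathsf T}$. The group law gives $U_c*U_c=tU_c$ and $U_0*U_0=tU_0$. Therefore
$$U_c(t)=\iint_{s+s'\le t}\Omega(ds)\;\frac rt\,U_0(r)\;\Omega^{\mathsf T}(ds'),\qquad r=t-s-s'. \tag{4.1}$$
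Set
$$\Theta(t)=\sup_{0<s\le t}s^{n/2}\|U_c(s)\|_*,\qquad\eta(t)=\int_0^tdr\;\frac rt\,\|U_0(r)V\|.$$
Then $\Theta(t)$ is finite by Proposition 4.1. Moreover $\eta(t)\to0$ as $t\to+\infty$, by Lemma 2.3(c) and dominated convergence.

In (4.1), one of $r,s,s'$ is at least $t/3$. We estimate the three contributions by (2.3).

- Where $r\ge t/3$, we use the norm $\|\cdot\|_*$ on $U_0(r)$. The contribution is $O(\omega^2t^{-n/2})$.
- Where $s\ge t/3$, we group the factors as $U_c(s)\cdot VU_0(r)\,\Omega^{\mathsf T}(ds')$ and use $\|\cdot\|_*$ on $U_c(s)$. The contribution is at most $(t/3)^{-n/2}\,\Theta(t)\,\eta(t)\,\omega$.
- Where $s'\ge t/3$, we group them as $\Omega(ds)\,U_0(r)V\cdot U_c(s')$ and get the same bound.

Thus $t^{n/2}\|U_c(t)\|_*\le C+C\eta(t)\Theta(t)$. Choose $T$ such that $C\eta\le\frac12$ on $[T,+\infty)$. Then $\Theta(t)\le\Theta(T)+C+\frac12\Theta(t)$ for all $t\ge T$, so $\Theta$ is bounded. $\square$

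*Proof of Theorem 1.2.* For $q=\infty$ and $t>0$, combine Theorems 3.1 and 4.2 with (2.3). Negative times follow by complex conjugation. The other exponents follow by interpolation with the $L^2$ bound. $\square$

## 5. Characterization of the free decay rate

We prove Theorem 1.1 by induction on $\ell$. Let $\tau_s$ be the translation by $s(\Lambda,0,\dots,0)$, where $\Lambda$ is a vertex. Then $\tau_{-s}H\tau_s-H_\Lambda$ is multiplication by a translate of $I_\Lambda$. It tends strongly to $0$ on $L^2(X)$ as $s\to+\infty$.

**(iii) implies (i).** This is Theorem 1.2 with $P=0$.

**(i) implies (iii).** By Duhamel's formula, $\tau_{-s}U(t)\tau_s\to U_\Lambda(t)$ strongly on $L^2(X)$. Hence $U_\Lambda$ satisfies (i). The free factor in (2.2) has $L^1\to L^\infty$ norm exactly $(2\pi|t|)^{-d/2}$ on $(\mathbb R\Lambda)^d$. Testing on tensor products, we obtain (i) for $H^\Lambda$. By induction, all proper subsystems satisfy (iii), and $H^\Lambda\ge0$.

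Next, (i) implies that $U(t)\to0$ weakly on $L^2(X)$. So $H$ has no eigenvalue, and $H\ge0$ by (F1). Lemma B.1 then shows that zero is regular for $H$.

**(iii) implies (ii).** By Theorem 3.1, $UV\in\mathcal L$. Choose $\varepsilon>0$ such that $\varepsilon\|UV\|_{\mathcal L}\le\frac12$, and let $\widetilde U$ be the propagator of $\widetilde H=H+\varepsilon V$. Then
$$\widetilde UV=UV-i\varepsilon\,(UV)*(\widetilde UV),$$
and $\widetilde UV\in\mathcal L$ by absorption, as in §3.3. Theorem 4.2 with $P=0$ gives (i) for $\widetilde H$. As we have just seen, this forces $\widetilde H\ge0$. Therefore
$$(1+\varepsilon)H=\widetilde H-\tfrac\varepsilon2\Delta\ge-\tfrac\varepsilon2\Delta .$$

**(ii) implies (iii).** Translating along $\Lambda$ gives $H_\Lambda\ge-\varepsilon\Delta$. Testing on $f\otimes g$ and dilating $g$, we obtain (ii) for $H^\Lambda$. By induction, proper subsystems satisfy (iii), and $H^\Lambda$ satisfies (i). By (2.2), so does $H_\Lambda$. As $H\ge0$, it remains to show that zero is regular for $H$.

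Let $\psi$ be a real solution of $H\psi=0$ which tends to $0$ at infinity. It is smooth, and $H_\Lambda\psi=-I_\Lambda\psi$. Lemma B.1 gives, for every vertex $\Lambda$ and almost every $x$,
$$|\psi(x)|\lesssim\int_Xdy\;|x-y|^{2-n}\,|I_\Lambda(y)|\,|\psi(y)|. \tag{5.1}$$
We may assume that $2<\sigma<\frac52$. Suppose that $|\psi(y)|\lesssim|y|^{-b}$ for some $0\le b\le\frac{n-2}2$. This is true for $b=0$. Given $x$, we use (5.1) with the vertex provided by Lemma 2.1. Then $|\psi(x)|$ is bounded by a multiple of a sum of integrals
$$\int_Xdy\;|x-y|^{2-n}\,|\alpha(y)|^{-\sigma}\,|y|^{-b},\qquad\text{where }|\alpha(x)|\ge c|x|.$$

Such an integral is homogeneous of degree $2-\sigma-b$ in $x$. Let us check that it is uniformly bounded when $|x|=1$. On a small fixed ball around $x$, both $|\alpha(y)|$ and $|y|$ are bounded below. Outside this ball we have $|x-y|\gtrsim1+|y|$, and we use polar coordinates. The function $|\alpha(\cdot)|^{-\sigma}$ is integrable on the unit sphere because $\sigma<d$. The radial integral
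$$\int_0^{+\infty}dr\;r^{n-1-\sigma-b}\,(1+r)^{2-n}$$
converges because $2<\sigma+b<n$.

Thus $b$ can be replaced by $b+\sigma-2$. After finitely many steps, we reach $b>\frac{n-2}2$. Let $\chi_R=\chi(\cdot/R)$, where $\chi\in C_c^\infty(X)$ is real and equals $1$ near the origin. By (ii),
$$\varepsilon\,\|\nabla(\chi_R\psi)\|_{L^2}^2\le(H(\chi_R\psi),\chi_R\psi)=\frac12\int_Xdx\;|\nabla\chi_R|^2\psi^2=O(R^{n-2-2b}).$$
Letting $R\to+\infty$, we find that $\psi$ is constant, hence zero. $\square$

**Remark 5.1.** Theorem 1.1 fails for $\sigma=2$, already when $X=\mathbb R^d$. Take $\psi=(1+|x|^2)^{-\epsilon}$ and $V=\Delta\psi/(2\psi)$. Then (1.2) holds with $\sigma=2$, and $|V|\lesssim\epsilon|x|^{-2}$. For small $\epsilon>0$, Hardy's inequality gives (ii). But $H\psi=0$, so (i) would contradict Lemma B.1.

## 6. Strichartz inequality

Call a pair $(p,q)$ admissible if $2\le p\le\infty$ and $\frac2p+\frac nq=\frac n2$.

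**Corollary 6.1.** *Under the hypotheses of Theorem 1.2, let $(p,q)$ and $(\tilde p,\tilde q)$ be admissible. The solution of $i\partial_tu=Hu+F$, $u(0)=f$, satisfies*
$$\|(1-P)u\|_{L^p(\mathbb R;L^q(X))}\lesssim\|f\|_{L^2(X)}+\|F\|_{L^{\tilde p'}(\mathbb R;L^{\tilde q'}(X))}.$$
*If $H\ge-\varepsilon\Delta$, and in particular for nonnegative potentials of any size, this holds with $P=0$.*

*Proof.* The operators $U_c(t)$ are contractions on $L^2(X)$, and $U_c(t)U_c(s)^*=U_c(t-s)$ maps $L^1$ to $L^\infty$ with norm $O(|t-s|^{-n/2})$. These are the hypotheses of [KeTa1998, Theorem 1.2]. The endpoint $p=2$ is allowed since $n\ge3$. $\square$

## Appendix A. Chains of free propagators

The following lemma was used in Proposition 3.3.

**Lemma A.1.** *Let $\alpha_1,\dots,\alpha_k$ be roots satisfying $(\star)$, and let $W_j\in C_c^\infty(\mathbb R^d)$. For $t_1,\dots,t_k>0$, the operator*
$$F=U_0(t_1)W_1(\alpha_1(x))\cdots U_0(t_k)W_k(\alpha_k(x))$$
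*is smoothing. Its kernel depends continuously on $(t_1,\dots,t_k)$ in $\mathcal S(X\times X)$.*

*Proof.* Put $s_j=t_1+\dots+t_j$. These numbers are distinct. Write $W_j(y)=\int d\eta_j\,w_j(\eta_j)e^{i\eta_j\cdot y}$ with $w_j\in\mathcal S(\mathbb R^d)$, and let $\alpha_j^*:\mathbb R^d\to X$ be the adjoint of $x\mapsto\alpha_j(x)$. Since $U_0(s)\,x\,U_0(-s)=x-sD$, the Weyl relations give
$$F\,U_0(-s_k)=\int_{\mathbb R^{dk}}d\eta\;e^{i\theta(\eta)}\,w_1(\eta_1)\cdots w_k(\eta_k)\;\varrho(\Gamma\eta).$$
Here $\theta$ is a real quadratic form depending continuously on the $s_j$, and
$$\Gamma\eta=\Big(\sum_j\alpha_j^*\eta_j,\ -\sum_js_j\,\alpha_j^*\eta_j\Big)\in X\times X .$$

We claim that $\Gamma$ is onto. If $(x,\xi)$ is orthogonal to its range, then $\alpha_j(x-s_j\xi)=0$ for every $j$. Hence $\alpha(x)=\alpha(\xi)=0$ for every root $\alpha$ which occurs twice. Apply $(\star)$ to the vertex associated with $x$ by Lemma 2.1. It gives such a root with $|\alpha(x)|\ge c|x|$, so $x=0$. In the same way, $\xi=0$.

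Integrating along the fibers of $\Gamma$, we put $FU_0(-s_k)$ in the form (2.1), with $\kappa\in\mathcal S(X\times X)$. Locally in $(t_j)$, the map $\Gamma$ can be completed to a linear isomorphism depending continuously on the parameters. So $\kappa$ depends continuously on them. Composition with $U_0(s_k)$ preserves both conclusions. $\square$

## Appendix B. A Green function bound

We combine the dispersive estimate with the finite propagation speed method of [CGT1982].

**Lemma B.1.** *Let $L=-\frac12\Delta+W$ on $\mathbb R^n$, $n\ge3$, where $W$ is real and bounded with all its derivatives. Assume that $L\ge0$ and that $\|e^{-itL}\|_{L^1\to L^\infty}\lesssim|t|^{-n/2}$. If $\psi$ is smooth and tends to $0$ at infinity, then*
$$|\psi(x)|\lesssim\int dy\;|x-y|^{2-n}\,|L\psi(y)|\qquad\text{for almost every }x.$$

*Proof.* Let $g\in\mathcal S(\mathbb R)$ be even, with Fourier transform supported in $[-1,1]$. By finite propagation speed, the kernel of $g(r\sqrt L)$ is supported in $|x-y|\le r$.

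Extend $\lambda\mapsto g(\sqrt\lambda)$ from $[0,+\infty)$ to a function $G\in\mathcal S(\mathbb R)$. By modifying $G$ on $(-2,-1)$, we may assume that its moments of order at most $n$ vanish. Then $G(\lambda)=\int dt\,\widetilde G(t)e^{-it\lambda}$, where $\widetilde G$ is a Schwartz function which is $O(|t|^{n+1})$ at the origin. As $L\ge0$,
$$\|g(r\sqrt L)\|_{L^1\to L^\infty}=\|G(r^2L)\|_{L^1\to L^\infty}\lesssim\int dt\;|\widetilde G(t)|\,|r^2t|^{-n/2}\lesssim r^{-n}.$$

Now take $g(0)=1$. The function $g_1(s)=-g'(s)/s$ is again even and Schwartz, with Fourier transform supported in $[-1,1]$. For $\varphi\in C_c^\infty(\mathbb R^n)$, we have
$$\varphi=g(R\sqrt L)\varphi+L\int_0^Rdr\;r\,g_1(r\sqrt L)\varphi,$$
and all these functions are smooth and compactly supported. Pairing with $\psi$, and using $\int_{|x-y|}^{+\infty}dr\,r^{1-n}\lesssim|x-y|^{2-n}$, we obtain for large $R$
$$|(\varphi,\psi)|\lesssim\|\varphi\|_{L^1}\,R^{-n}\int_{|y|\le2R}dy\,|\psi(y)|+\iint dx\,dy\;|\varphi(x)|\,|x-y|^{2-n}\,|L\psi(y)|.$$
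The first term tends to $0$ as $R\to+\infty$. The lemma follows since $\varphi$ is arbitrary. $\square$

## References

[AnZh2024] J.-Ph. Anker and H.-W. Zhang. Wave equation on general noncompact symmetric spaces. *Amer. J. Math.* 146 (2024). arXiv:2010.08467.

[Bec2011] M. Beceanu. New estimates for a time-dependent Schrödinger equation. *Duke Math. J.* 159 (2011).

[BeGo2012] M. Beceanu and M. Goldberg. Schrödinger dispersive estimates for a scaling-critical class of potentials. *Comm. Math. Phys.* 314 (2012).

[CFKS1987] H. Cycon, R. Froese, W. Kirsch and B. Simon. *Schrödinger Operators.* Springer, 1987.

[CGT1982] J. Cheeger, M. Gromov and M. Taylor. Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds. *J. Differential Geom.* 17 (1982).

[Fol1989] G. Folland. *Harmonic Analysis in Phase Space.* Princeton Univ. Press, 1989.

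[FrHe1982] R. Froese and I. Herbst. Exponential bounds and absence of positive eigenvalues for $N$-body Schrödinger operators. *Comm. Math. Phys.* 87 (1982).

[GoVi2006] M. Goldberg and M. Visan. A counterexample to dispersive estimates for Schrödinger operators in higher dimensions. *Comm. Math. Phys.* 266 (2006).

[Hon2017] Y. Hong. Strichartz estimates for $N$-body Schrödinger operators with small potential interactions. *Discrete Contin. Dyn. Syst.* 37 (2017).

[Hun1966] W. Hunziker. On the space-time behavior of Schroedinger wavefunctions. *J. Math. Phys.* 7 (1966).

[HuSi2000] W. Hunziker and I. M. Sigal. The quantum $N$-body problem. *J. Math. Phys.* 41 (2000).

[IoOC1972] R. Iorio and M. O'Carroll. Asymptotic completeness for multi-particle Schroedinger Hamiltonians with weak potentials. *Comm. Math. Phys.* 27 (1972).

[JMP1984] A. Jensen, É. Mourre and P. Perry. Multiple commutator estimates and resolvent smoothness in quantum scattering theory. *Ann. Inst. H. Poincaré Phys. Théor.* 41 (1984).

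[JSS1991] J.-L. Journé, A. Soffer and C. Sogge. Decay estimates for Schrödinger operators. *Comm. Pure Appl. Math.* 44 (1991).

[KeTa1998] M. Keel and T. Tao. Endpoint Strichartz estimates. *Amer. J. Math.* 120 (1998).

[MaVa2005] R. Mazzeo and A. Vasy. Analytic continuation of the resolvent of the Laplacian on symmetric spaces of noncompact type. *J. Funct. Anal.* 228 (2005).

[PSS1981] P. Perry, I. M. Sigal and B. Simon. Spectral analysis of $N$-body Schrödinger operators. *Ann. of Math.* 114 (1981).

[ReSi1978] M. Reed and B. Simon. *Methods of Modern Mathematical Physics IV.* Academic Press, 1978.

[RoSc2004] I. Rodnianski and W. Schlag. Time decay for solutions of Schrödinger equations with rough and time-dependent potentials. *Invent. Math.* 155 (2004).

[RSS2005] I. Rodnianski, W. Schlag and A. Soffer. Dispersive analysis of charge transfer models. *Comm. Pure Appl. Math.* 58 (2005).

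[Sch2007] W. Schlag. Dispersive estimates for Schrödinger operators: a survey. In *Mathematical Aspects of Nonlinear Dispersive Equations*, Ann. of Math. Stud. 163, 2007.

[SiSo1987] I. M. Sigal and A. Soffer. The $N$-particle scattering problem: asymptotic completeness for short-range systems. *Ann. of Math.* 126 (1987).

[Ski1991] E. Skibsted. Propagation estimates for $N$-body Schroedinger operators. *Comm. Math. Phys.* 142 (1991).

[Yaj1995] K. Yajima. The $W^{k,p}$-continuity of wave operators for Schrödinger operators. *J. Math. Soc. Japan* 47 (1995).
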